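\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\sect}[1]{\medskip\begin{center}{\bf #1}\end{center}}
\newcommand{\E}{{\bf E}}
\newcommand{\Pb}{{\bf P}}
\newcommand{\D}{{\cal D}}
\newcommand{\done}{\hfill$\blacktriangle$\medskip}

\begin{document}

\begin{center}
{\large\bf ON THE LARGEST TOLERABLE NOISE IN INTERACTIVE \\
COMMUNICATION OVER THREE OR MORE LETTERS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\normalsize
Two parties hold a conversation over a $q$-ary channel in which an
adversary may alter a given fraction of all letters sent. No separate
feedback link is available. The largest tolerable fraction was known
to be $1/6$ for $q=2$ and to approach $1/4$ as $q\to\infty$. We prove
that it equals $1/4$ for every $q\ge3$. The coding method is
deterministic and lengthens the conversation by a constant factor.
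\end{quotation}

\sect{\S\,1. Introduction and main results}

Alice and Bob have private inputs and wish to carry out a protocol
$\pi$ in which $n$ bits are exchanged. Their channel has an alphabet
of $q$ letters. An adversary, who knows the inputs and sees everything
that is sent, may replace letters by other letters; each replacement is
an {\it error}. The sender is not told what was delivered.

A {\it simulation} of $\pi$ is a protocol for this channel whose length
and order of speaking are fixed in advance. At its end both parties
output the transcript of $\pi$. It {\it tolerates} the fraction
$\alpha$ if both outputs are correct whenever the errors, in the two
directions together, make up at most that fraction of all letters. If
the parties use private coins, success with probability $2/3$ is
required. Let $\alpha_q$ be the supremum of those $\alpha$ for which
every $\pi$ has such a simulation.

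Schulman \cite{Sch} showed that a positive fraction can be tolerated
with a simulation of length $O(n)$. Braverman and Rao \cite{BR} proved
that $\alpha_q\le1/4$. They also attained $1/4-\varepsilon$, using an
alphabet that grows as $\varepsilon\to0$. Concatenating their scheme
with a $q$-ary code gives $(1-1/q)/4$. For $q=2$ this value $1/8$ was
improved in \cite{EKS}, and Gupta and Zhang \cite{GZ1,GZ2} then proved
that $\alpha_2=1/6$. Efremenko, Gelles and Haeupler \cite{EGH} attained
$1/4-\varepsilon$ with three letters, but in a stronger model, where
each sender has a free noiseless feedback link. Without that link, the
best bounds known to us for three letters were
$$
1/6\le\alpha_3\le1/4 .
$$
Our main result closes this gap.

\medskip
{T h e o r e m \,1}. {\it For every $\varepsilon>0$ there is a constant
$C(\varepsilon)$ such that every protocol $\pi$ with $n$ bits has a
deterministic ternary simulation of length at most $C(\varepsilon)n$
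that tolerates the fraction $1/4-\varepsilon$.}

\medskip
{C o r o l l a r y \,1}. {\it For every $q\ge3$ we have
$\alpha_q=1/4$.}

\medskip
Together with \cite{GZ1}, this determines $\alpha_q$ for all alphabets.
It also shows that the free feedback of \cite{EGH} does not raise the
threshold for any $q$.

Most of the work concerns a single exchange of two messages. We need it
in a form where the receiver assigns a penalty to each possible message.

\medskip
{T h e o r e m \,2}. {\it Let $\Sigma$ be a finite set and $\eta>0$.
For some $\ell$ there is a deterministic ternary protocol with the
following properties. Each party starts with a message from $\Sigma$,
sends $\ell$ letters, and computes a function $p:\Sigma\to[0,1]$ such
that
\begin{equation}\label{pen1}
p(s)+p(s')\ge1-\eta\qquad\mbox{for all }s\ne s'.
\end{equation}
If $s^*$ is the message of the other party and $e\ell$ errors occur in
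the two directions together, then}
\begin{equation}\label{pen2}
p(s^*)\le e .
\end{equation}

{\it Remark} 1. Our starting point is an idea of Burnashev and Yamamoto
\cite{BY}, who studied error exponents of the binary symmetric channel.
Noisy feedback can tell the transmitter which message competes with the
true one, and the two can then be separated by opposite codewords. For
one-way transmission against an adversary, noisy feedback was used in
\cite{GKZ,EKSZ}. From \cite{GZ1} we take the use of questions and
answers, and the rule of accepting a word with a probability that is
linear in its distance. Section 4 is the scheme of \cite{BR}, proved
again because our errors are soft and affect both directions at once.
The new elements are the denials and suspensions of \S\,3 and their
analysis.

{\it Remark} 2. The binary code of \cite{GZ1} has relative distances
$2/3$ and $1/2$. The distances $1$ and $3/4$ available with four letters
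are in the same ratio, so that argument can presumably be adapted to
$q\ge4$, although we have not seen this stated. With three letters the
ratio is worse, and this is the essential case of Theorem 1.

{\it Remark} 3. The constant $C(\varepsilon)$ is very large, and no
claim is made about running time.

\medskip
The method is outlined in \S\,2. Theorem 2 is proved in \S\,3, Theorem 1
in \S\,4, and Corollary 1 in \S\,5. An inequality for the code is
deferred to \S\,6.

\sect{\S\,2. Informal description of the transmission method}

Let each party send half of the letters. Suppose the adversary wants
Bob to see the same thing in two runs, in which Alice has different
inputs. To tolerate $1/4$, we must make him pay, in the two runs
together, about one error for each letter of Alice. A large ternary code
forces only $2/3$.

\underline{Idea}. As in \cite{BY}, Bob tells Alice which candidates he
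needs to separate. These candidates then use {\it opposite} words, that
is, words that differ in every position. Bob's request can be corrupted
too. However, requests are at relative distance $2/3$, so making one
unreadable costs $1/3$. An Alice who cannot read the request falls back
on an ordinary code, and the loss is $1-2/3=1/3$. With three letters
the two amounts are exactly equal.

\underline{Observation}. Bob has no spare letters for requests, because
Alice must learn his input at the same time. Every word has to serve
both directions. This is possible because a repeated question is
predictable. When Bob answers the question of a candidate $z$, that
candidate simply asks it again. Any other candidate sends a word opposite
to that question, which we call a {\it denial}. A denial still has a
choice of two letters in each position, and uses it to carry the sender's
own question.

Two denials are only at distance $1/2$, so answering a false candidate
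causes a loss. Part of it was paid by the adversary when he imitated that
candidate. To recover the rest, Bob sometimes ignores the next question
that he hears from the same candidate.

\sect{\S\,3. Exchange of two messages. Proof of Theorem 2}

We first build a test that separates three classes of candidates. Each
party has an {\it identity} from a finite set $I$. A function
$\delta:I\times I\to{\mathbb Z}_3$ is given, and $\delta(y,x)$ is
regarded as the answer of $x$ to the question of $y$. A {\it run} is
specified by the two identities and all delivered letters.

\medskip
{L e m m a \,1}. {\it For any $I$, $\delta$ and $\eta>0$ there is a
deterministic ternary protocol, in which each party sends $\ell_0$
letters, with the following property. Suppose that in two runs one of
the parties has the same identity $y$ and receives the same letters,
while the other has identities $x$ and $x'$ with
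$\delta(y,x)\ne\delta(y,x')$. Then the two runs together contain at
least $(1-\eta)\ell_0$ errors.}

\medskip
\underline{Code}. Take independent random variables $Q_x$ and $A_x$,
$x\in I$, uniform on ${\mathbb Z}_3$, and $\xi_{z,x}$, $z\ne x$, uniform
on $\{1,2\}$. Their joint sample space $\Omega$ is finite and its points
are equiprobable. We use $\Omega$ as the set of positions, so that each
${\mathbb Z}_3$-valued random variable is a word. The code consists of
$$
\mbox{questions }Q_x,\qquad
\mbox{denials }D_{z,x}=Q_z+\xi_{z,x},\qquad
\mbox{answers }A_z+i,\quad i\in{\mathbb Z}_3 .
$$
The words $Q_x$ and $D_{z,x}$ have the {\it name} $x$. An answer $A_z+i$
has no name and is {\it addressed} to $z$.

For each $z$ the set $\D_z=\{D_{z,x}:x\ne z\}$ is called a
{\it cluster}. Every question and every answer forms a cluster by
itself. Let $d$ denote relative Hamming distance. Two different words of
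$\D_z$ are at distance $1/2$. The word $Q_z$ is at distance $1$ from each
word of $\D_z$, and different answers addressed to $z$ are at distance
$1$. All other pairs of words are independent and are at distance $2/3$.

A word will be sent in several copies. For a received block $r$, let
$d(r,u)$ be its relative distance from the repeated word $u$. Define the
{\it margin} of a word and of a set of words by
$$
\mu(u)=1-3d(r,u),\qquad \mu(G)=\sum_{u\in G}\mu(u).
$$
By the triangle inequality, all words with positive margin lie in one
cluster. The following fact is proved in \S\,6.

\medskip
{L e m m a \,2}. {\it For any block $r$ and any nonempty subset $G$ of a
cluster,}

a) $\mu(G)\le1$;

b) $\mu(G)+\mu(u)\le0$ {\it for every word $u$ outside that cluster};

c) $\mu(G)+\mu(u)+\mu(u')\le-1$ {\it for all words $u,u'\notin G$ with
$d(u,u')=1$.}

\medskip
Write $a_+=\max\{a,0\}$ and put
\begin{equation}\label{sigma}
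\sigma_z(r)=\max\bigl(\{0\}\cup
\{\mu(G):\ G\subseteq\D_z,\ |G|\ge2\}\bigr).
\end{equation}
Then $\sigma_z(r)\le1$ by Lemma 2a.

\underline{Transmission}. The {\it reply} of the identity $x$ to a word
$v$ is defined as
$$
\begin{array}{ll}
A_z+\delta(z,x), & \mbox{if $v$ has the name $z$},\\
Q_x, & \mbox{if $v$ is an answer addressed to $x$},\\
D_{z,x}, & \mbox{if $v$ is an answer addressed to $z\ne x$}.
\end{array}
$$
Fix large integers $T$ and $K$. The parties alternate for $2T$ steps,
sending one word at each step. Alice begins with her question. Each
party keeps a set of {\it suspended} identities, which is empty at the
start. At each later step the sender, who has identity $x$ and has just
received a block $r$, acts as follows.

1) If his own previous word was an answer addressed to $z$, he suspends
$z$ with probability $\sigma_z(r)$, rounded up to a multiple of $1/K$.

2) He {\it hears} at most one word. The word $u$ is heard with
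probability $\mu(u)_+$, rounded down to a multiple of $1/K$. By Lemma 2a
these probabilities sum to at most one.

3) If he hears nothing, he sends $Q_x$. If he hears a word whose name is
suspended, he lifts that suspension and sends $Q_x$. Otherwise he sends
his reply to the word heard.

The coins in this description are removed by following all their outcomes
in parallel. A step needs two independent uniform elements of
$\{1,\ldots,K\}$. Let a {\it draw} be a list of such pairs, one for each
identity, and let $H$ be the set of all draws. A party with identity $x$
uses only the entry $x$ of a draw.

The letters sent at each step are indexed by $\Omega\times H^{2T}$. For
fixed $h_1,\ldots,h_t$, consider the positions whose sequence of draws
begins with these values. At step $t$ they carry copies of the word
prescribed for these draws. The receiver takes all of them as his block
$r$. At step $t+1$ he divides the corresponding positions according to
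$h_{t+1}$ and applies rules 1)--3) in each part. This protocol is
deterministic, and $\ell_0=T|\Omega||H|^{2T}$.

In the analysis we regard $h_1,h_2,\ldots$ as independent and uniform.
Whatever the adversary does, the word $u$ and the block $r$ of step $t$
depend only on $h_1,\ldots,h_t$. The fraction of errors at that step
equals $\E\,d(r,u)$.

\medskip
P r o o f \;o f \;L e m m a \,1. Call the party with identity $y$ the
{\it listener} and the other party the {\it speaker}. We use the same
draws in both runs, so the listener behaves identically in them. All sums
below are over the $T-1$ steps of the speaker that are different from
steps $1$ and $2T$.

Fix such a step. Let $v$ be the preceding word of the listener, let $u$
and $u'$ be the words of the speaker in the two runs, and let $r$ be the
block that the listener receives in both.

\medskip
{\it The listener's side.} Here margins refer to $r$. Let $Z$ be the set
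of named words that have positive margin and a name other than $x$ and
$x'$. It lies in one cluster and contains neither $u$ nor $u'$. Put
\begin{equation}\label{Lambda}
\Lambda=1+\mu(Z)+\mu(u)+\mu(u')=3+\mu(Z)-3d(r,u)-3d(r,u').
\end{equation}
We distinguish four cases.

C a s e \,1. If $d(u,u')=1$, then $\Lambda\le0$. This follows from
Lemma 2c, or from the triangle inequality when $Z$ is empty.

C a s e \,2. If $u$ and $u'$ lie in different clusters, then
$\Lambda\le1$. Indeed, suppose that $Z$ is empty or lies in the cluster
of one of these words, say $u$. Then Lemma 2b applies to $G=Z\cup\{u\}$
and $u'$. Otherwise $\mu(Z)>0$, and Lemma 2b gives both
$\mu(Z)+\mu(u)\le0$ and $\mu(u')\le0$.

C a s e \,3. If $u$ and $u'$ are different words of $\D_z$, then
$\Lambda\le1+\sigma_z(r)\le2$. For $Z\subseteq\D_z$ this follows from
(\ref{sigma}). Otherwise the last argument of Case 2 applies.

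C a s e \,4. If $u=u'$, then $\Lambda\le3$. This is clear when $Z$ is
empty. Otherwise the last argument of Case 2 applies again, because $u$
is an answer and so lies outside the cluster of $Z$.

Put $B=1+\sigma_z(r)$ if $v$ is an answer addressed to some
$z\notin\{x,x'\}$, and $B=0$ otherwise. In the first situation the
replies of $x$ and $x'$ to $v$ are $D_{z,x}$ and $D_{z,x'}$. In the
second they are at distance $1$: they are either two different answers
addressed to $y$, or a question and one of its denials. Hence
$\Lambda\le B$ whenever $u$ and $u'$ are the two replies to $v$.

Let $F$ be the event that in the first run the speaker does not hear
$v$, or hears it while its name is suspended. Define $F'$ in the same way
for the second run. Outside $F\cup F'$ the words $u$ and $u'$ are the two
replies to $v$.

Let $W$ be the event that $u$ and $u'$ lie in one cluster and are not the
two replies to $v$. It can occur in only two ways. Either both speakers
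heard words with the same name $z$, where $z\ne y$ because
$\delta(y,x)\ne\delta(y,x')$. Or both heard answers addressed to the same
$z$, and $v$ is not such an answer. In both situations each speaker heard
a word other than $v$, so $W\subseteq F\cap F'$. The four cases now give
\begin{equation}\label{point}
\Lambda\le B+{\bf 1}_{F\cup F'}+2\cdot{\bf 1}_W .
\end{equation}

Next we bound the sum of the terms $B$. Each time the listener hears the
name $z$, he either answers $z$ or lifts its suspension. He suspends $z$
only just after answering it, when it is not suspended. So the number of
his answers to $z$, plus the number of its suspensions, exceeds the
number of times he hears the name $z$ by at most one.

Sum this over $z\notin\{x,x'\}$. The expected number of these answers and
suspensions is at least $\E\sum B$. The probability of hearing such a
name in $r$ is at most $\mu(Z)$, and at most one more hearing can come
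from step $1$. Therefore
\begin{equation}\label{credit}
\E\sum\bigl(B-\mu(Z)\bigr)\le|I|+1 .
\end{equation}

{\it The speaker's side.} Condition on all draws before the step under
consideration. Let $\rho$ be the block delivered to the speaker in the
first run; margins now refer to $\rho$. Put
$$
c=d(\rho,v),\qquad \varphi=\max_{w\ne v}\mu(w)_+,\qquad
a=\Pb(v\mbox{ is not heard}),\qquad b=\Pb(F)\ge a .
$$
Primes denote the same quantities in the second run. We have
\begin{equation}\label{a}
\min\{1,3c\}\le a\le\min\{1,3c\}+1/K .
\end{equation}
Different words are at distance at least $1/2$, so
\begin{equation}\label{phi}
3c\ge1/2+\varphi\qquad\mbox{whenever }\varphi>0 .
\end{equation}
Thus $a\ge2\varphi$ if $\varphi\le1/2$, and $a=1$ if $\varphi>1/2$.

Since $x\ne x'$, the two speakers use independent entries of the draw.
The words that one speaker can hear lie in one cluster. They are either a
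single word or denials with different names. Hence, given the word heard
in one run, at most one word in the other run leads to $W$. It follows
that
$$
\Pb(W)\le\min\{\varphi a',\varphi'a\}.
$$
If $\varphi\le1/2$ or $\varphi'\le1/2$, this gives
$2\Pb(W)\le aa'\le bb'$. Otherwise $b=b'=1$ and
$2\Pb(W)\le\varphi+\varphi'$. As $\Pb(F\cup F')=b+b'-bb'$, in both
situations
\begin{equation}\label{split}
\Pb(F\cup F')+2\Pb(W)\le
b+(\varphi-1/2)_++b'+(\varphi'-1/2)_+ .
\end{equation}

Let $s$ be the probability that the speaker of the first run suspends $y$
at this step. Then $s\le\sigma_y(\rho)+1/K$. We claim that
\begin{equation}\label{pay}
a+s+(\varphi-1/2)_+\le3c+2/K .
\end{equation}
The listener never sends a word of $\D_y$, so $v\notin\D_y$, and
Lemma 2b gives $\sigma_y(\rho)\le(3c-1)_+$. Together with (\ref{a}), this
proves (\ref{pay}) for $\varphi\le1/2$.

Now let $\varphi=\mu(w)>1/2$, where $w\ne v$. If $w\notin\D_y$, then
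$\sigma_y(\rho)=0$ by Lemma 2b, and (\ref{pay}) follows from (\ref{phi}).
If $w\in\D_y$, then $d(v,w)\ge2/3$, so $3c\ge1+\varphi$. Every other word
of $\D_y$ has margin at most $1/2-\varphi<0$. Hence
$\sigma_y(\rho)\le1/2$, and (\ref{pay}) follows again.

The difference $b-a$ is the probability of hearing $v$ while its name $y$
is suspended. Each such hearing lifts a suspension of $y$, so
$\E\sum(b-a)\le\E\sum s$. By (\ref{pay}),
\begin{equation}\label{speaker}
\E\sum\bigl(b+(\varphi-1/2)_+\bigr)\le3\,\E\sum c+2T/K ,
\end{equation}
and the same holds in the second run.

\medskip
{\it Conclusion.} Sum (\ref{point}) over the steps and take expectations.
Using (\ref{Lambda}), (\ref{credit}), (\ref{split}) and (\ref{speaker}),
we obtain
$$
\E\sum\bigl(d(r,u)+d(r,u')+c+c'\bigr)\ge
T-1-\frac{|I|+1}{3}-\frac{4T}{3K}\,.
$$
The left-hand side, multiplied by $\ell_0/T$, is at most the number of
errors in the two runs. It remains to take $T$ and $K$ large. \done

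\underline{Decoding}. After the test, the party with identity $y$
computes three numbers $c_0,c_1,c_2$. To find $c_i$, he considers all
runs that agree with his identity and his received letters and in which
the other identity $x$ satisfies $\delta(y,x)=i$. He takes the least
number of errors in such a run and divides it by $\ell_0$. If the result
exceeds $1$, or there is no such run, he puts $c_i=1$. By Lemma 1,
\begin{equation}\label{classes}
c_i+c_j\ge1-\eta\qquad\mbox{for }i\ne j .
\end{equation}
For the true class $i$, the actual number of errors is at least
$c_i\ell_0$.

\medskip
P r o o f \;o f \;T h e o r e m \,2. We may assume $|\Sigma|\ge2$. Let an
identity be a pair $(s,f)$, where $s\in\Sigma$ and
$f:\Sigma\to{\mathbb Z}_3$. Define $\delta((s,f),(s',f'))=f(s')$. The
parties perform the test $J$ times, starting afresh each time. Each party
always uses his own message as $s$, and chooses $f$ by the usual method
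of exponential weights, applied to pairs.

Namely, he keeps totals $C(s)$, $s\in\Sigma$, which are initially zero.
After each test he adds $c_{f(s)}$ to $C(s)$. Before a test he computes
$$
m_s=e^{-\eta C(s)},\qquad
\Phi=\sum_{\{s,s'\}:\,s\ne s'}m_sm_{s'},\qquad
w_s=\frac{m_s}{\Phi}\sum_{s'\ne s}m_{s'} .
$$
Here $w_s\le1$ and $\sum w_s=2$. He goes through $\Sigma$ in a fixed
order and finds the element at which the running sum of the $w_s$ first
exceeds $1$. The three classes of $f$ are the elements before it, that
element itself, and the elements after it. Their weights $W_0,W_1,W_2$
are each at most $1$. The numbers $1-W_i$ are nonnegative and sum to $1$,
so (\ref{classes}) gives
$$
\sum_sw_sc_{f(s)}=\sum_i(1-W_i)\sum_{j\ne i}c_j\ge1-\eta .
$$
Since $e^{-t}\le1-t+t^2/2$ for $t\ge0$, the test multiplies $\Phi$ by at
most
$$
1-\eta(1-\eta)+2\eta^2\le e^{-\eta(1-3\eta)} .
$$
Initially $\Phi\le|\Sigma|^2$. Choose $J\ge2\eta^{-2}\ln|\Sigma|$. Then
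at the end $C(s)+C(s')\ge(1-4\eta)J$ for all $s\ne s'$.

Put $\ell=J\ell_0$ and $p(s)=C(s)/J$. Inequality (\ref{pen2}) follows
from the bound for the true class in each test. Inequality (\ref{pen1})
follows on replacing $\eta$ by $\eta/4$. \done

\sect{\S\,4. Arbitrary protocols. Proof of Theorem 1}

By padding $\pi$, which multiplies its length by at most a constant, we
may assume that the parties send its $n$ bits alternately, Alice first. A
{\it node} is a nonempty binary string of length at most $n$. It
{\it belongs} to the party who sends its last bit. Let $v_k$ be the first
$k$ bits of the true transcript.

We use Schulman's theorem on tree codes \cite{Sch} in the following form.
{\it For every finite set $\Gamma$ and $0<\eta<1$ there is a finite set
$\Sigma$ with this property. For every $N$, the strings over $\Gamma$ of
length at most $N$ can be labelled by elements of $\Sigma$ so that,
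whenever two strings of length $i$ first differ in position $j+1$, their
prefixes of lengths $j+1,\ldots,i$ have different labels for at least
$(1-\eta)(i-j)$ of these lengths.}

Take $\Gamma=\{0,1,\#,\$\}$. The simulation has $N$ rounds. In each round
each party appends one symbol of $\Gamma$ to a string of his own. The
labels of the two new strings are then exchanged by Theorem 2. Let
$e_i\ell$ be the number of errors in round $i$.

\underline{Decoding}. After round $i$, a party estimates the other's
string by a string of length $i$ whose prefix labels have the least total
penalty. Put
$$
\theta=\frac{(1-\eta)^2}{2},\qquad
\Delta(i)=\theta i-\sum_{t\le i}e_t .
$$
Suppose that the estimate is first wrong in position $j+1$. By
(\ref{pen1}), over rounds $j+1,\ldots,i$ the penalties of the estimate
and of the true string total at least $2\theta(i-j)$. The true string has
at least half of this total. So (\ref{pen2}) gives
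\begin{equation}\label{wrong}
\Delta(i)\le\Delta(j).
\end{equation}

\underline{Transmission}. The strings are used to {\it announce} nodes. A
party announces a node of length $k\ge3$ only after he has announced its
prefix of length $k-2$. Its description consists of $\#$, the last two
bits of the node, the binary expansion of a number $\lambda$, and $\$$.
Here $\lambda$ is the number of rounds from the end of the description of
that prefix to the start of the present one. For $k\le2$ we put
$\lambda=0$, and a single bit is padded to two.

A description has at most $5+\log_2(1+\lambda)$ symbols. The node is
announced in the round in which its description is completed. Incomplete
or meaningless descriptions are ignored when a string is read.

Before each round, a party forms a path that starts from the empty
transcript. At his own turns he follows $\pi$ with his input. At the
other party's turns he takes the one-bit extension that is announced
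earliest in his current estimate, and stops if there is none. His
{\it target} is the first node of this path that belongs to him and that
he has not yet announced.

If he is in the middle of describing the target, he continues. Otherwise
he starts its description. If there is no target, he appends $\#$. After
round $N$ he forms the path once more and outputs it.

\medskip
We now estimate the number of errors needed for a failure. Let $t_k$ be
the round in which $v_k$ is announced, with $t_k=\infty$ if it never is.
Put $t_{-1}=t_0=0$ and $\tau_k=\max_{j\le k}t_j$, and define
$$
M_k=\max_{0\le i\le\min\{\tau_k,N\}}\Delta(i).
$$
Thus $M_0=0$. For every $k$ with $\tau_{k-1}\le N$ we claim that
\begin{equation}\label{step}
M_k\le M_{k-1}+L_k,\qquad
L_k=5+\log_2\bigl(1+\min\{t_k,N\}-t_{k-2}\bigr).
\end{equation}

Let $\tau_{k-1}<i\le\min\{\tau_k,N\}$, so that $i\le t_k$. Call a round
$j\ge\tau_{k-1}$ {\it clear} if, after it, the owner of $v_k$ has the
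first $\tau_{k-1}$ symbols of the other's string right. A party announces
only nodes whose last bit is dictated by his own input. Therefore, after
a clear round $j<t_k$, the owner's path passes through $v_1,\ldots,v_k$
and his target is $v_k$.

Let $j^*$ be the last round in $[\tau_{k-1},i]$ that is not clear, or
$j^*=\tau_{k-1}$ if all are clear. By (\ref{wrong}),
$\Delta(j^*)\le M_{k-1}$. The rounds $j^*+2,\ldots,i$ all belong to one
uninterrupted description of $v_k$, so $i-j^*\le L_k+1$. Since $\Delta$
grows by at most $\theta\le1/2$ per round,
$\Delta(i)\le M_{k-1}+L_k$. This proves (\ref{step}).

The differences $\min\{t_k,N\}-t_{k-2}$ are nonnegative. They telescope
separately for odd and for even $k$, so their sum is at most $2N$. By
concavity of the logarithm, every $M_k$ is at most
$$
M=n\bigl(5+\log_2(1+2N/n)\bigr).
$$

If $\tau_n\le N$ and both final estimates are right in their first
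$\tau_n$ symbols, then both parties output $v_n$. If $\tau_n>N$, then
$\Delta(N)\le M$ by the definition of $M_n$. If $\tau_n\le N$ and a final
estimate is wrong within its first $\tau_n$ symbols, then
$\Delta(N)\le M$ by (\ref{wrong}). So a failure requires
$\sum e_t\ge\theta N-M$.

The simulation has $2\ell N$ letters. In a failed run the fraction of
errors is therefore at least
$$
\frac{\theta}{2}-\frac{M}{2N}\ge\frac14-\frac{\eta}{2}-\frac{M}{2N}\,.
$$
We may assume $\varepsilon<1/4$. Take $\eta=\varepsilon$ and $N=C_0n$,
where the integer $C_0$ satisfies
$5+\log_2(1+2C_0)<\varepsilon C_0$. Then this fraction exceeds
$1/4-\varepsilon$. Both $\ell$ and $C_0$ depend only on $\varepsilon$,
and Theorem 1 follows. \done

\sect{\S\,5. Can more letters do better?}

For $q>3$, the parties can use three of the letters and read any other
delivered letter as $0$. This does not increase the number of errors, so
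Theorem 1 gives $\alpha_q\ge1/4$ for every $q\ge3$.

For completeness we recall the opposite inequality from \cite{BR}. Let
$\pi$ exchange two long inputs, and let its simulation have length $m$.
One party, say Alice, sends at most $m/2$ letters. Fix Bob's input and
two inputs $x\ne x'$ for Alice.

If Alice has $x$, the adversary replaces the first half of her letters by
those of a copy of Alice with input $x'$. If she has $x'$, he replaces
the second half by those of a copy with input $x$. In each case the copy
is given the letters that Bob sends. Bob's view has the same distribution
in the two cases, so in one of them he errs with probability at least
$1/2$. At most $m/4+1$ errors are used, and $m\to\infty$ as the inputs
grow. Hence $\alpha_q\le1/4$, which proves Corollary 1. \done

\sect{\S\,6. Auxiliary results}

{\bf An inequality for random signs}. Let $S_g$ be the sum of $g$
independent uniform signs, and let $\beta_g=\Pb(S_g=0)$. Then
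\begin{equation}\label{signs}
3\,\E|S_g|+2\beta_g\le g+2,\qquad g\ge1 .
\end{equation}
For $g=1,\ldots,6$ the left-hand side equals $3$, $4$, $9/2$, $21/4$,
$45/8$ and $25/4$. For $g\ge7$ it is at most $3\sqrt g+1\le g+2$.

\medskip
{\bf Proof of Lemma 2}. Probabilities below refer to a uniformly chosen
position of the block. Let $g=|G|$. At a given position, let $n_i$ be the
number of words of $G$ that have the letter $i$, and let
$\kappa=\max_in_i$.

Since $G$ is a single word or a set of denials from one cluster, $\kappa$
is distributed as $(g+|S_g|)/2$. The maximum is attained by two letters
with probability $\beta_g$, and by one letter otherwise. By
(\ref{signs}),
\begin{equation}\label{kappa}
3\,\E\kappa+\beta_g\le2g+1 .
\end{equation}
Writing $r$ also for the received letter at the chosen position, we have
$$
\mu(G)=3\,\E n_r-2g,\qquad \mu(u)=3\,\Pb(r=u)-2 .
$$
Part a) follows from $n_r\le\kappa$ and (\ref{kappa}).

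Suppose next that $G\subseteq\D_z$. Where $r=Q_z$ we have
$n_r=0\le\kappa-1$. Hence $\mu(G)\le1-3\,\Pb(r=Q_z)$, that is,
\begin{equation}\label{own}
\mu(G)+\mu(Q_z)\le-1 .
\end{equation}

b) If $g=1$, use the triangle inequality. If $G\subseteq\D_z$ and
$u=Q_z$, use (\ref{own}). In all other cases $u$ is uniform and
independent of $G$. The quantity $n_r+{\bf 1}\{r=u\}$ is at most
$\kappa+1$, and can exceed $\kappa$ only if the letter of $u$ attains the
maximum. This has probability $(1+\beta_g)/3$. By (\ref{kappa}),
$$
\mu(G)+\mu(u)\le3\,\E\kappa+1+\beta_g-2g-2\le0 .
$$

c) The words $u,u'$ are either two answers addressed to some $z$, or
$Q_z$ and a word of $\D_z$. In the first situation $G$ may consist of the
third answer addressed to $z$, and then the three margins sum to $-3$. In
the second situation $G$ may lie in $\D_z$. Then we add the denial to $G$
and apply (\ref{own}).

In all other cases the pair $u,u'$ is independent of $G$. At each
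position let $t$ be the letter different from both $u$ and $u'$. It is
uniform and independent of $G$, and
$$
\mu(u)+\mu(u')=-1-3\,\Pb(r=t).
$$
The quantity $n_r-{\bf 1}\{r=t\}$ is at most $\kappa$. It is at most
$\kappa-1$ when $t$ is the only letter attaining the maximum, which has
probability $(1-\beta_g)/3$. By (\ref{kappa}),
$$
\mu(G)+\mu(u)+\mu(u')\le3\,\E\kappa-(1-\beta_g)-2g-1\le-1 .
$$
This completes the proof. \done

\end{document}
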